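\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\def\R{{\bf R}}\def\C{{\bf C}}\def\Z{{\bf Z}}\def\Q{{\bf Q}}
\def\E{{\cal E}}\def\B{{\cal B}}\def\cR{{\cal R}}
\def\ep{\varepsilon}\def\<{\langle}\def\>{\rangle}
\def\hb{\hfill\vrule height0.18cm width0.14cm}

\title{The Fadell-Rabinowitz index and a convex counterexample to Rabinowitz's minimal period conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
{\it In this paper, we show that Rabinowitz's minimal period conjecture is false even for convex Hamiltonians. For every $n\ge4$ and $T>0$ there is a smooth convex superquadratic Hamiltonian on $\R^{2n}$ which has no solution of minimal period $T$. Its Hessian is positive definite away from the origin and one closed orbit, so the positivity assumption in the theorem of Ekeland and Hofer cannot be dropped. On the other hand, every convex superquadratic $C^1$ Hamiltonian has a $T$-periodic solution of minimal period at least $T/(n+1)$, and one of minimal period $T$ if it is even. For these existence results we use the Fadell-Rabinowitz index to bound the multiplicity of the lowest critical orbit. For the counterexample we move a critical orbit onto a double cover along a spiral of infinite length.}
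\end{abstract}

\section{Introduction and main results}

This paper is concerned with the minimal periods of the solutions of the autonomous Hamiltonian system
\begin{equation}\dot x=i\nabla H(x),\qquad x\in\R^{2n}=\C^n.\label{1.1}\end{equation}
In 1978, Rabinowitz \cite{Rab} proved that (\ref{1.1}) has a nonconstant $T$-periodic solution for every $T>0$ under the following conditions.

(H1) $H\in C^1(\R^{2n},\R)$ and $H\ge0$.

(H2) $H(x)=o(|x|^2)$ as $x\to0$.

(H3) There is $\mu>2$ such that $0<\mu H(x)\le\<\nabla H(x),x\>$ for large $|x|$.

\noindent He conjectured that there is always a solution whose {\it minimal} period is $T$. The conjecture is recorded as open in \cite{Zho}.

The first result was obtained by Ambrosetti and Mancini \cite{AmM} in 1981 for a class of convex Hamiltonians. In 1985, Ekeland and Hofer \cite{EkH} proved the conjecture when $H$ is $C^2$ and $H''(x)$ is positive definite for $x\ne0$. Since then, much work has gone into relaxing this assumption to convexity. Dong and Long \cite{DoL} replaced it by a condition on Maslov-type indices. Assuming only $H''\ge0$, Fei, Kim and Wang \cite{FKW} found a $T$-periodic solution of minimal period at least $T/(2n)$, and Zhang \cite{Zh1} proved the conjecture when $H$ is also even. For reversible systems and for even potentials we refer to \cite{Zh2}, \cite{Zho}, \cite{DuW} and their references.

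We prove the following two theorems.

\medskip
{\bf Theorem 1.1.} {\it Let $n\ge4$ and $T>0$. There is a convex function $H\in C^\infty(\R^{2n},\R)$ satisfying (H1)-(H3) such that (\ref{1.1}) has no solution of minimal period $T$. Moreover, $H''$ is positive definite everywhere except at the origin and on one closed orbit of minimal period $T/2$.}

\medskip
{\bf Theorem 1.2.} {\it Let $H$ be convex and satisfy (H1), (H2) and $H(x)/|x|^2\to\infty$ as $|x|\to\infty$. Then for every $T>0$ the system (\ref{1.1}) has a solution of minimal period $T/k$ for some integer $1\le k\le n+1$. If $H$ is even, it has a solution of minimal period $T$.}

\medskip
{\bf Remark 1.3.} (i) Theorem 1.1 disproves the conjecture in the semipositive class studied in \cite{FKW}, and shows that evenness cannot be removed from \cite{Zh1}. Theorem 1.2 improves the constant $2n$ of \cite{FKW} to $n+1$. Unlike \cite{FKW} and \cite{Zh1}, it needs neither second derivatives nor (H3). We do not decide the convex case for $n=2,3$.

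(ii) The proof of Theorem 1.2 adapts the argument of Liu \cite{Liu} for closed geodesics on Finsler $\mathbb{R}P^n$. There the Fadell-Rabinowitz index of the non-contractible loops, among which only odd iterates occur, gives critical orbits of prescribed degree, and an index estimate for iterates shows that the lowest ones are prime. Section 2 carries this over to (\ref{1.1}), with antiperiodic loops in the role of non-contractible ones. For periodic loops the index estimate loses up to $2n$ dimensions. Sections 3-5, which are logically independent of Section 2, show that a loss really occurs: two flat directions of $H$ can absorb the two units of index gained by a double cover.

(iii) Reducing a nearly resonant system to an invariant function goes back to Weinstein and Moser (cf. \cite{Mos}). Lemmas 3.3 and 3.4 are an equivariant form of the classical device of pushing a critical point to infinity along a ray. The main difficulty is to do this without losing convexity.

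\medskip
Replacing $H$ by $TH$, we assume $T=1$, and we call a solution {\it prime} if its minimal period is $1$. We write $\<\cdot,\cdot\>$ for the real inner product and $\mu_j=\pi|z_j|^2$. The flow of $\sum\nu_j\mu_j$ is $z_j\mapsto e^{2\pi i\nu_jt}z_j$, and we call the $\nu_j$ its {\it frequencies}. The letter $C$ denotes varying positive constants.

\section{Fadell-Rabinowitz index theory for convex Hamiltonian systems}

Let $H^*(BS^1;\Q)=\Q[\eta]$. The Fadell-Rabinowitz index \cite{FaR} of an $S^1$-space $Y$ is the least $d$ such that $\eta^d=0$ in $H^*_{S^1}(Y;\Q)$. If there is an equivariant map $Y\to Y'$, the index of $Y$ is at most that of $Y'$. The unit sphere of a complex representation without nonzero fixed vectors has index equal to the complex dimension.

Let $\E=H^{1/2}(\R/\Z,\C^n)$. In the {\it even case}, that is when $H$ is even, let $\E$ instead be the subspace of loops with $x(t+\frac12)=-x(t)$. Write $x=\sum x_me^{2\pi imt}$, and let $\E^+$, $\E^-$, $\E_N$ be spanned by the modes with $m>0$, $m\le0$, $|m|\le N$ respectively. Put $\E^\pm_N=\E^\pm\cap\E_N$ and
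$$A(x)=\frac12\int_0^1\<ix,\dot x\>\,dt=\pi\sum m|x_m|^2,\qquad \Phi(x)=\int_0^1H(x)\,dt-A(x).$$

For a $C^1$ loop $x$ and a partition $0=t_0<\dots<t_m=1$, let $d_j=x(t_j)-x(t_{j-1})$. Let $A_j$ be the value of $A$ on the arc $x|_{[t_{j-1},t_j]}$ closed by its chord. Define
$$\B(\lambda)=\sum_jA_j\lambda_j^2+\frac12\sum_{j<l}\lambda_j\lambda_l\<id_j,d_l\>,\qquad\lambda\in\R^m.$$
We regard $\lambda$ as a step function. If $\sum\lambda_jd_j=0$, then a primitive $y$ of $\lambda\dot x$ is a loop and $A(y)=\B(\lambda)$. In the even case we only use partitions invariant under the shift by $\frac12$. Consider the following property of $x$.

\smallskip
(P) {\it If $\B$ is positive definite for a partition into $m$ arcs, then $m\le2n+2$, and $m\le4$ in the even case.}
\smallskip

\noindent This property is preserved under $C^1$ limits.

\medskip
{\bf Lemma 2.1.} {\it Let $H\ge0$ be smooth with $H''$ positive definite and bounded. Suppose that $\nabla H(x)-2\Lambda x$ is bounded for some $\Lambda\in(\pi,\infty)\setminus\pi\Z$, and that $\Phi\le-2c_0<0$ on a sphere in $\E^+$ centered at $0$. Then (\ref{1.1}) has a solution $x\in\E$ with $\Phi(x)\le-c_0$ which satisfies (P).}

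{\bf Proof.} Let $\Phi_N=\Phi|_{\E_N}$ and $d=\dim_\C\E_N^+$. Since $\Lambda\notin\pi\Z$, we have $|\nabla\Phi_N|\to\infty$ at infinity, and the critical points of $\Phi_N$ are bounded in $H^1$ uniformly in $N$.

The set $\{\Phi_N\le-2c_0\}$ has index at least $d$. Since $\Lambda>\pi$, the function $\Phi_N$ is bounded below on the span of the modes $m\le1$. Projecting onto the remaining modes, we see that $\{\Phi_N\le-c\}$ has index less than $d$ for large $c$.

By \cite{Was}, we may approximate $\Phi_N$ in $C^2$ by invariant functions whose critical orbits are nondegenerate. For these, $\eta^{d-1}$ is nonzero below the level $-c_0$ and zero on a lower sublevel set. So the relative equivariant cohomology of this pair is nonzero in degree $2d-2$. Orbits at these levels have finite isotropy, so each contributes only in the degree equal to its Morse index. Hence one of them has index $2d-2$. In the limit we obtain a critical point $x_N$ of $\Phi_N$ with $\Phi(x_N)\le-c_0$ such that
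\begin{equation}\Phi_N''(x_N)\text{ has at most }\dim_\R\E_N^-+1\text{ positive eigenvalues.}\label{2.1}\end{equation}
A subsequence of $x_N$ converges, uniformly and in $\E$, to a solution $x$ with $\Phi(x)\le-c_0$.

Suppose that (P) fails. Then $\B$ is positive definite on a two-dimensional space $V$ of step functions with $\int\lambda=0$ and $\int\lambda\dot x=0$. In the even case we take $\lambda$ of period $\frac12$, so that the second condition is automatic. For $\lambda\in V$, let $y$ and $\beta$ be the primitives of $\lambda\dot x$ and $\lambda$ with mean zero. We have
$$-i\dot y=\lambda\nabla H(x)=\Big(-i\frac d{dt}-H''(x)\Big)(\beta\dot x),\qquad\<\nabla H(x),\dot x\>=0.$$
It follows that for $\xi\in\E^-$,
$$\Phi''(x)[\,y-\beta\dot x+\xi\,]=2\B(\lambda)-2A(\xi)+\int_0^1\<H''(x)(y+\xi),y+\xi\>\,dt.$$
The right side is uniformly positive definite on $V\oplus\E^-$. For large $N$, positivity persists if we project $y-\beta\dot x$ to $\E_N$ and replace $\Phi''(x)$ by $\Phi''(x_N)$. This contradicts (\ref{2.1}).\hb

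\medskip
{\bf Proof of Theorem 1.2.} Put $m=2n+4$, and choose $r$ with $H(x)>2m^2|x|^2$ for $|x|\ge r$. Let
$$H_*(x)=\inf_y\big(H(y)+L|x-y|\big)+\Lambda\max(|x|-r,0)^2.$$
For large $L$ and large $\Lambda\notin\pi\Z$, this is a convex $C^1$ function. It equals $H$ for $|x|\le r$ and exceeds $2m^2|x|^2$ for $|x|\ge r$.

Let $H_\nu$ be the sum of $|x|^2/\nu$ and a radial mollification of $H_*$ at scale $1/\nu$. By (H2) and the embedding $\E\subset L^4$, Lemma 2.1 applies to $H_\nu$ for large $\nu$, with $c_0$ independent of $\nu$. The resulting solutions are bounded in $H^1$. So a subsequence converges in $C^1$ to a nonconstant solution $x$ for $H_*$ which satisfies (P).

Let $R=\max|x|$. The function $H_*$ is constant along $x$, and convexity gives $A(x)\ge\frac12H_*(x)>0$. Divide $[0,1]$ into $m$ intervals on which $\frac12\<ix,\dot x\>$ has equal integrals. Then
$$\B(\lambda)\ge\big(A(x)/m-mR^2\big)|\lambda|^2.$$
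By (P), $H_*(x)\le2A(x)\le2m^2R^2$. Thus $R<r$, and $x$ solves (\ref{1.1}).

Let $1/k$ be the minimal period of $x$. By continuity there is $t_*\in(0,1/k)$ such that the chord from $x(0)$ to $x(t_*)$ cuts the simple loop into two parts with the same value of $A$. Partition $[0,1]$ at the points $j/k$ and $j/k+t_*$. The $2k$ chords are parallel, so $\B(\lambda)=\frac{A(x)}{2k}|\lambda|^2$. By (P), $k\le n+1$. In the even case $k$ is odd and we can take $t_*=1/(2k)$. Then (P) gives $2k\le4$, so $k=1$.\hb

\section{Removing free critical orbits of invariant functions}

The following lemma is the argument of Yorke \cite{Yor} in a rotating frame.

\medskip
{\bf Lemma 3.1.} {\it Let $I=\sum k_j\mu_j$ with $k_j\in\Z$, and let $\varrho_t$ be the circle action it generates. Suppose that on an invariant open set the function $G=H-I$ is invariant and $\|G''\|<2\pi$. Then every $1$-periodic solution of (\ref{1.1}) in this set has the form $\varrho_t(x_0)$ with $dG(x_0)=0$.}

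{\bf Proof.} The loop $y(t)=\varrho_{-t}x(t)$ satisfies $\dot y=i\nabla G(y)$, and hence $\ddot y=iG''(y)\dot y$. Wirtinger's inequality $\|\ddot y\|_{L^2}\ge2\pi\|\dot y\|_{L^2}$ forces $\dot y=0$.\hb

\medskip
Thus prime solutions correspond to critical orbits on which the action is free. From now on all functions are smooth. Coordinates near free orbits are coordinates on the orbit space.

\medskip
{\bf Definition 3.2.} {\it Let $g$ be invariant, and let $y$ be a free nondegenerate critical orbit with indefinite Hessian and value $c$. Let $p$ be a non-free orbit with $g(p)=c$ and $dg(p)\ne0$. An {\bf escape ray} from $y$ to $p$ is an embedded ray $\Gamma$ of free orbits in $\{g=c\}$ which starts at $y$ along a straight line in a Morse chart, contains no other critical orbit, and converges to $p$.}

\medskip
The ray may have infinite length. We need a normal form along it. Near $y$ we can write $g=c+u\ell+q_0(v)$, where $q_0$ is a nondegenerate diagonal quadratic form and $\Gamma$ is the nonnegative $\ell$-axis. After rescaling $u$ and $\ell$, this chart covers $|\ell|<5$.

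Along the rest of $\overline\Gamma$, extend $\partial_u$ to an invariant vector field transverse to the levels of $g$. Let $\Sigma$ be the space of its flow lines in a thin neighborhood of $\overline\Gamma$ and of the $\ell$-axis. Extend $(\ell,v)$ to tubular coordinates along $\Gamma$ in $\Sigma/S^1$, with $\ell\to\infty$ at $p$. Coordinates already given along a compact piece of $\Gamma\setminus\{y\}$ can be kept, since orientations can be matched by reflecting one Morse coordinate in $v$.

Choose invariant functions $\lambda$ and $q$ on $\Sigma$ as follows. The function $\lambda=\lambda(\ell)$ is nondecreasing, equals $\ell$ for $\ell\le2$, and equals $3$ for $\ell\ge4$ and near $p$. Near $\Gamma$ we have $q=q_\ell(v)$, where $q_\ell$ is a family of quadratic forms equal to $q_0$ for $\ell\le2$. We may prescribe $q_\ell$ on a bounded interval. Beyond it we multiply a fixed form by a positive function which decays so fast that $q$ extends smoothly to $p$. For $\ell\ge1$ redefine $u=(g-c-q)/\lambda$. Then on a neighborhood $U=(-r,r)\times\Sigma$ of $\overline\Gamma$,
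\begin{equation}g=c+u\lambda+q.\label{3.1}\end{equation}

Let $\theta:\Sigma\to[0,1]$ be invariant and compactly supported, with $\theta=1$ exactly on $\{v=0,\ \ell\ge-1\}\cup p$. Let $\lambda_1(\ell)$ equal $\ell$ for $\ell\le-1$, satisfy $\lambda_1'>0$ for $\ell<1$, and vanish for $\ell\ge1$ and near $p$. Let $B(u)=u\chi(u/r)$, where $\chi$ is even, supported in $(-1,1)$, nonincreasing on $[0,1]$, and equal to $1$ exactly at $0$. Then $0\le B(u)/u<1$ and $B'(u)<1$ for $u\ne0$. Put
\begin{equation}g_1=g-B(u)(\lambda-\lambda_1)\theta,\qquad\Gamma^+=\Gamma\cap\{\ell\ge1\}.\label{3.2}\end{equation}

{\bf Lemma 3.3.} {\it For small $r$, the critical set of $g_1$ in $U$ is $\Gamma^+\cup p$. Where $\lambda_1=0$, we have $\partial_ug_1>0$ off this set. Near $\Gamma$,}
\begin{equation}g_1=c+(u-B(u))\lambda(\ell)+B(u)\lambda_1(\ell)+q_\ell(v)+O(|u||v|^2).\label{3.3}\end{equation}

{\bf Proof.} Formula (\ref{3.3}) holds because $1-\theta=O(|v|^2)$. Where $\lambda_1=0$, we have $\partial_ug_1=\lambda(1-B'\theta)$, which proves the assertions there.

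For $\ell<1$ we have $\partial_vg_1=\nabla q_0(v)+O(r|v|)$, so a critical point has $v=0$. On $v=0$, the derivative $\partial_\ell g_1=(u-B)+B\lambda_1'$ vanishes only for $u=0$, and there $\partial_ug_1=\lambda_1<0$.\hb

\medskip
{\bf Lemma 3.4.} {\it Suppose that near $\Gamma$ an invariant function has the form
$$G=c'+\ep\big((u-B(u))\lambda(\ell)+B(u)\lambda_1(\ell)\big)+R(u,\ell,v),\qquad\ep>0,$$
where $v$ may include further variables, $R=O(|v|^2)$, and $\partial_v^2R$ is nondegenerate along $\Gamma$. Suppose also that its critical set near $\Gamma$ is $\Gamma^+$. Then a smooth invariant perturbation, supported near $\overline\Gamma$ and flat at $p$, removes $\Gamma^+$ and creates no critical points. It can be taken arbitrarily small in the strong $C^\infty$ topology on the complement of $p$.}

{\bf Proof.} Choose a neighborhood $O$ of $\Gamma$ on which $B(u)/u\ge\frac12$, and on which $\partial_vG=0$ only for $v=0$. Let $\chi_1$ be a cut-off function supported in $O$ and equal to $1$ on a smaller neighborhood $O'$. Let $\varphi(\ell)\ge0$ vanish for $\ell\le0$, with $\varphi'<0$ for $\ell\ge\frac12$. Such functions can be arbitrarily small in the strong topology. Consider $\hat G=G-\chi_1\varphi u$.

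For small $\varphi$, the perturbation is flat at $p$ and creates no critical points outside $O'$. In $O'$ a critical point has $v=0$, and there
$$\partial_\ell\hat G=\ep\big((u-B)\lambda'+B\lambda_1'\big)-u\varphi'$$
has the sign of $u$. At $u=v=0$ we have $\partial_u\hat G=\ep\lambda_1-\varphi<0$.\hb

\section{A convex Hamiltonian without prime solutions}

We call $Q=\sum\nu_j\mu_j$ {\it nonresonant} if all $\nu_j$ are positive and none is an integer. The aim of this section is the following result.

\medskip
{\bf Proposition 4.1.} {\it For $n\ge4$ there is a convex Hamiltonian $H$ on $\C^n$ without prime solutions such that:

(a) $\nabla H(0)=0$ and $\|H''(0)\|<2\pi$;

(b) $H''$ is positive definite off one orbit of minimal period $\frac12$, and uniformly so outside a compact set;

(c) $H-Q$ and its gradient are bounded, for a nonresonant $Q$ with $\nu_3>1$.}

\medskip
{\bf Proof.} We use coordinates $(z,w,w')\in\C^3\times\C\times\C^{n-4}$. The parameters $\tau,\ep,w_0,M,\delta$ below are fixed in this order.

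\medskip
{\bf Step 1.} {\it An integrable Hamiltonian on $\C^3$.}

Let $s=\mu_1+\mu_2+\mu_3$. Choose a nondecreasing function $a(s)$ with $a=0$ for $s\le4$ and $a=1$ for $s\ge s_*-1$, where $s_*$ is large. Put
$$K_0=s+a(s)\mu_3,\quad I_1=s,\quad I_2=s+\mu_3,\quad\cR_1=\{a<\tfrac23\},\quad\cR_2=\{a>\tfrac13\}.$$
We take $|sa'|+|s^2a''|$ so small that $K_0''\ge5$ everywhere and $\|(K_0-I_k)''\|\le5$ on $\cR_k$.

On $\cR_k$ we use the circle action generated by $I_k$, and we call a function {\it symmetric} if it is invariant on each $\cR_k$. The non-free orbits are the origin and the circles on the $z_3$-axis in $\cR_2$. A symmetric Hamiltonian conserves $s$ on $\cR_1$, so each of its solutions stays in one of the two regions.

Let $g=\sum_jb_j(s)\mu_j/s$. Here each $b_j$ is a nonzero multiple of $s$ near $0$ and near $\infty$, and we require the following for $s>0$.

(i) $b_1'<0$ and $b_1<b_2$. The only critical point of $b_2$ is a nondegenerate minimum at $s=1$, with value $c_2$.

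(ii) Where $a\le\frac13$, we have $b_2<b_3$, and the only critical point of $b_3$ is a nondegenerate minimum at $s=1$, with value $c_3<b_2(2)$.

(iii) Where $a\ge\frac23$, we have $b_3<b_2$, and also $b_3<b_1$ if $s\le s_*$. In this range $b_3'<0$ whenever $b_3=b_1$, and $b_3$ takes each of the values $c_2,c_3$ exactly once, with positive derivative.

For (iii), let $b_3$ cross $b_1$ while both decrease, and let it increase afterwards.

A function $\sum B_j(s)\mu_j/s$ is critical at $z\ne0$ if and only if the $B_j$ with $z_j\ne0$ are equal and $\sum B_j'\mu_j=0$. For $K_0+\ep g-I_k$ we have
$$B_1=\ep b_1,\qquad B_2=\ep b_2,\qquad B_3=(a-k+1)s+\ep b_3.$$
So for small $\ep>0$ there are just two free critical orbits, namely the circles $y_2$ and $y_3$ with $s=1$ on the $z_2$-axis and the $z_3$-axis. On the orbit space, the Hessian of $g$ has signature $(3,2)$ at $y_2$ and $(1,4)$ at $y_3$. For $j=2,3$, let $p_j$ be the circle on the $z_3$-axis with $s>s_*$ and $g=c_j$.

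\medskip
{\bf Step 2.} {\it Two escape rays.}

We choose an escape ray $\Gamma_j$ of $g$ from $y_j$ to $p_j$, made of three parts. The middle part, which we call the {\it neck}, consists of the orbits through
$$\{z_1>0,\ z_2>0,\ z_3=0,\ g=c_j,\ 2\le s\le s_*\}.$$
The first part lies in $\{s\le2\}$ and the last in $\{s\ge s_*\}$. They exist because, for each $s$ in $(1,2]$ or in $[s_*,s(p_j)]$, the level $c_j$ cuts the open simplex $\{\sum\mu_l=s,\ \mu_l>0\}$ in a segment of regular points. These segments form two connected surfaces, whose closures contain $y_j$, respectively $p_j$, and the adjacent end of the neck.

In particular, we can take $z_1>0$ and $z_3\ge0$ on the last part. Near $p_3$, the level $c_3$ in the slice $\{z_3>0\}$ has coordinates $(z_1,z_2)$. We let $\Gamma_3$ end with the spiral
\begin{equation}z_1=\rho,\qquad z_2=\rho\,e^{i/\rho^2},\qquad\rho\searrow0.\label{4.1}\end{equation}

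Along the necks we take $\ell=s+{\rm const}$ and $v=(\vartheta,\zeta)$, where
$$\vartheta=\arg(z_2/z_1),\qquad\zeta=\sqrt\pi\,z_3(\bar z_1/|z_1|)^k\quad\text{on }\cR_k.$$
Functions of $u,s,\vartheta$ and $|\zeta|^2=\mu_3$ are invariant under both actions. We choose all cut-off functions on $\cR_1\cap\cR_2$ to depend on $\zeta$ only through $|\zeta|^2$. The local arguments of Section 3 then apply and produce symmetric functions.

On the necks put $q_\ell=-\vartheta^2+\alpha(s)|\zeta|^2$, and on the other parts keep $q_\ell$ nondegenerate. For $\Gamma_2$ take $\alpha=1$ where $a\le\frac13$, and $\alpha=-1$ where $a\ge\frac23$. For $\Gamma_3$ do the same for $s\ge3.6$, but let $\alpha=-1$ for $s\le3.4$, with $|\alpha|\le1$ in between. These choices agree with the signatures at $y_2$ and $y_3$.

Apply (\ref{3.2}) to both rays, in disjoint neighborhoods, and put $K=K_0+\ep g_1$. In these neighborhoods $K_0-I_k$ is either zero or $(a-k+1)|\zeta|^2$, so it does not depend on $u$. By Lemma 3.3, the free critical orbits of $K-I_k$ form $\Gamma_2^+\cup\Gamma_3^+$.

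For small $\ep$, the Hessian of $K-I_k$ in $v$ is nondegenerate along both rays, except on $\Gamma_3$ at the zeros of $\alpha$ in $[3.4,3.6]$. This is the only obstruction to Lemma 3.4. We remove it by coupling $\zeta$ to $w$, at the price of a negative Hessian in $w$ along the rest of $\Gamma_3$. A symplectic change of variables will restore convexity.

\medskip
{\bf Step 3.} {\it The coupling and the change of variables.}

With the principal branch of the root, put
$$E(z)=\frac{z_3}{z_1}\Big(1+\frac{z_3}{z_1^2}\Big)^{-1/2}.$$
This function is holomorphic near the neck and the last part of $\Gamma_3$, and the flow of $I_2$ multiplies it by $e^{2\pi it}$. On these parts $t=z_3/z_1^2\ge0$, so
$$\partial E/\partial z_3=z_1^{-1}(1+t/2)(1+t)^{-3/2}\ne0.$$
Near $p_3$, the function $E$ is a branch of $z_3(z_1^2+z_3)^{-1/2}$. So there its derivatives are bounded, and $E$ and $\partial E/\partial z_3$ are bounded away from zero.

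In a small invariant neighborhood $V$ of $p_3$, put $\rho=|z_1|$, $Z_j=z_j\overline E/|E|$ and
$$D=\rho^{-2}\big(|Z_1-\rho|^2+|Z_2-\rho e^{i/\rho^2}|^2+|g-c_3|^2\big),\qquad T_j=\{D\le j/100\},\quad1\le j\le4.$$
The $T_j$ are invariant tubes around the spiral. They avoid the branch cut of $E$, and their points lie within distance $C\rho$ of $p_3$. On $T_4$, let $\Theta$ be the argument of $Z_2$ nearest to $\rho^{-2}$. Since $|\nabla^j\Theta|\le C_j\rho^{-j}$ for $j\ge1$,
\begin{equation}|\nabla\sqrt\Theta|\le C,\qquad|\nabla^2\sqrt\Theta|\le C/\rho,\qquad\rho\sqrt\Theta\to1\ \text{ as }\rho\to0.\label{4.2}\end{equation}
Thus $\sqrt\Theta$ tends to infinity at $p_3$ although its gradient is bounded. This is the purpose of the spiral.

We choose three real symmetric functions $h\ge0$, $\kappa\ge0$ and $\beta$ near $\Gamma_3$. The functions $\kappa$ and $\beta$ depend only on $\ell$, and so does $h$ up to the end of the neck. On the neck write $\sigma=\sqrt\pi\,h/|z_1|$. From $y_3$ up to $s=3$, let $h=\kappa=0$ and $\beta=1$. As $s$ runs through $[3,4]$, do the following in turn:

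-- raise $\kappa$ to $2$, and then $\sigma$ to $2$, before $s=3.4$;

-- put $\beta=-\alpha$ on $[3.4,3.6]$;

-- lower $\kappa$ to $0$ on $[3.8,4]$.

\noindent On all of the ray beyond $s=3.6$, let $-1<\beta<0$ and $d\beta/d\ell>0$. Keep $\kappa=0$ beyond $s=4$, keep $\sigma\ge2$ on the rest of the neck, and let $h$ be a constant $h_0$ near its end. Then on the neck
\begin{equation}\alpha\beta-\kappa^2<0,\qquad\alpha\sigma^2+2\kappa\sigma+\beta>0\qquad\text{where }a\le\tfrac13.\label{4.3}\end{equation}
On the last part put $h=h_0e^{-\tau\psi}$, where $\tau>0$ and $\psi$ is a fixed invariant function equal to $0$ near the neck and to $\sqrt\Theta$ on $T_4$.

Call a function on $T_4$ {\it moderate} if it and each of its derivatives are bounded by a power of $1/\rho$. The functions $D$ and $\log h$ are moderate, while $h$ decays faster than every power of $\rho$. Hence we can cut off $hE$ to obtain a smooth compactly supported function $F:\C^3\to\C$, flat at $p_3$, with $F=hE$ near $\Gamma_3$. In $V$ we use a cut-off function of $D$, so that $F=hE$ on $T_2$ and $F=0$ outside $T_3$.

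We also cut off $\kappa$ and $\beta$ in a thin neighborhood of $\Gamma_3$, which in $V$ lies inside $T_1$. We let $\beta(\ell)$ decay so fast that $\beta/h^2$ is bounded and moderate, and
\begin{equation}|\partial_u\beta|<\partial_ug_1\quad\text{on }(V\cap{\rm supp}\,\beta)\setminus\overline{\Gamma_3}.\label{4.4}\end{equation}

For a symmetric function $e\ge0$ to be chosen, define
$$L(z,w)=K(z)+2\ep\kappa\,{\rm Re}(\bar w\zeta)+(\ep\beta+e)|w|^2,\qquad S(z,w)={\rm Im}\big(w\overline{F(z)}\big).$$
Let $\Psi_\delta$ be the time-one map of
\begin{equation}\dot z=i\nabla_zS,\qquad\dot w=\delta^2\,i\nabla_wS,\label{4.5}\end{equation}
and put $L_\delta=L\circ\Psi_\delta$.

\medskip
{\bf Step 4.} {\it We can choose $\tau,\ep,e$, a constant $\gamma>0$, and a bounded, not necessarily continuous function $m\ge0$ which is positive off $p_3$, such that for all small $\delta$ and all $(\xi,\omega)\in\C^3\times\C$,}
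\begin{equation}L_\delta''(z,0)[\xi,\omega]\ge\gamma\big(|\xi|^2+m(z)^2|\omega|^2\big),\qquad|\partial_w^3L_\delta(z,0)|+|F(z)|\le Cm(z).\label{4.6}\end{equation}

First let $\delta=0$ and $e=0$. Put $X=i\nabla_zS(\cdot,\omega)$. For any function $f(z)$, Taylor's formula gives
\begin{equation}(f\circ\Psi_0)''(z,0)[\xi,\omega]=f''(z)[\xi]+2\,db(\xi)+db(X),\qquad b=df(X)=-d_zS(i\nabla f).\label{4.7}\end{equation}

Near the neck of $\Gamma_3$ we have $F=hz_3/z_1+O(|z_3|^2)$, and the flow of $K_0$ rotates $z_3/z_1$ with frequency $a$. So on the neck $X=(0,0,h\omega/\bar z_1)$, and $\nabla b=2\pi aX$ for $f=K_0$. The contribution of $K_0$ to $L_0''$ is therefore
\begin{equation}2\pi\big(|\xi|^2+a|\xi_3+X_3|^2\big).\label{4.8}\end{equation}
This is positive definite in $(\xi,\omega)$ where $a\ge\frac13$. The remaining terms contribute $\ep$ times a fixed form. Where $a\le\frac13$ we have $d\zeta(X)=\sigma\omega$, so by (\ref{3.3}) that form equals $2(\alpha\sigma^2+2\kappa\sigma+\beta)|\omega|^2$ on $\xi=0$. By (\ref{4.3}), $L_0''$ is positive definite along the neck for small $\ep$. It is also positive definite along the first part of $\Gamma_3$, where $F=\kappa=0$ and $\beta=1$.

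On the last part and on $T_2$ we have $K_0=I_2$, so $b=2\pi h\,{\rm Re}(\omega\overline E)$. Put $X^0=\omega\,\overline{\partial E/\partial z}$. By (\ref{4.2}), both $X$ and $\nabla b/2\pi$ have the form $hX^0+O(\tau h|\omega|)$. So $K_0$ contributes
\begin{equation}2\pi\big(|\xi+hX^0|^2+|\xi_3|^2\big)+O(\tau)\big(|\xi|^2+h^2|\omega|^2\big).\label{4.9}\end{equation}
Since $|X^0_3|\ge|\omega|/C$, this is at least a positive multiple of $|\xi|^2+h^2|\omega|^2$ for small $\tau$. Fix such a $\tau$.

On $T_2$ we have $|dg_1|\le C\rho$, because $dg_1(p_3)=0$, and $|\nabla X|\le Ch|\omega|/\rho$ by (\ref{4.2}). So by (\ref{4.7}) the terms with $g_1$ and $\beta$ contribute $O(\ep)(|\xi|^2+h^2|\omega|^2)$. Fix $\ep$ so small that the lower bound survives, that $\|\ep g_1''\|<\frac12$, and that the earlier requirements on $\ep$ hold.

Now $L_0''(z,0)$ is positive definite near $\Gamma_3$, and on $T_2$ it satisfies the first inequality of (\ref{4.6}) with $m=h$. On $T_3$ it is at least $|\xi|^2-Ch^2\rho^{-N}|\omega|^2$ for some $N$, by (\ref{4.7}).

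Choose a symmetric function $e_0\ge0$, constant outside a compact set, whose zero set consists of $p_3$ and a thin neighborhood of $\Gamma_3$ on which $L_0''(z,0)$ is positive definite. In $V$ we require this neighborhood to be $T_1$, the quotient $e_0/h^2$ to be moderate, and $e_0\ge h^2\rho^{-N}$ on $T_3\setminus T_2$. To achieve this, multiply $h^2\rho^{-N}$ by a cut-off function of $D$, and add a sufficiently flat function with the required zero set.

Let $e$ be a large multiple of $e_0$. This adds $2e|\omega|^2$ to the Hessian. So the first inequality of (\ref{4.6}) holds for $\delta=0$ with
$$m=1\ \text{ off }V,\qquad m=h\ \text{ on }T_3,\qquad m=\sqrt e\ \text{ on }V\setminus T_3.$$

It remains to prove the second inequality and to pass to $\delta>0$. Off the support of $F$ the map $\Psi_\delta$ is the identity, and away from $p_3$ both assertions follow by compactness. So let $z_0\in T_3$ be close to $p_3$. Put $h_*=(h\rho^{-N'})(z_0)$ and $\hat w=h_*w$.

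For a large fixed $N'$, the functions $F/h_*$ and $(\ep\beta+e)/h_*^2$ are bounded in $C^6$ on the ball of radius $\rho(z_0)^4$ about $z_0$, uniformly in $z_0$. In the variables $(z,\hat w)$, the system (\ref{4.5}) keeps its form, with $F/h_*$ and $\delta h_*$ in place of $F$ and $\delta$. The trajectory through $(z_0,0)$ has length $O(\delta^2h_*^2)$, so it stays over this ball. Therefore, in these variables, the $3$-jet of $L_\delta$ at $(z_0,0)$ is bounded and differs from that of $L_0$ by $O(\delta^2h_*^2)$. Since $h_*^2\le Ch$, we get
$$|\partial_w^3L_\delta|\le Ch_*^3\le Ch,\qquad|(L_\delta-L_0)''[\xi,\omega]|\le C\delta^2(|\xi|^2+h^2|\omega|^2)$$
at $(z_0,0)$. Also $|F|\le Ch$. This proves (\ref{4.6}).

\medskip
{\bf Step 5.} {\it Convexity.}

By (\ref{4.6}) and Taylor's formula, $L_\delta''(z,w)[\xi,\omega]$ differs from its value at $w=0$ by at most
$$C|w|\big(|\xi|^2+|\xi||\omega|+m|\omega|^2+|w||\omega|^2\big).$$
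Hence there is $w_0\in(0,1)$ such that for $|w|\le w_0$ and small $\delta$,
\begin{equation}L_\delta''(z,w)[\xi,\omega]\ge\frac\gamma2\big(|\xi|^2+m^2|\omega|^2\big)-C|w|^2|\omega|^2.\label{4.10}\end{equation}
We also take $w_0$ so small that, for $|w|\le w_0$, the Hessians in $z$ of $L$ and $L_0$ are within $\frac12$ of $K''$.

In $L$ and $S$, replace $w$ by $\chi_0(w)w$, where the cut-off function $\chi_0$ equals $1$ for $|w|\le w_0/2$ and $0$ for $|w|\ge w_0$. We keep the same notation. For small $\delta$, (\ref{4.10}) still holds when $|w|\le w_0/4$. Let $f$ be a convex function which equals $t^2$ for $t\le1$ and is affine for large $t$. Put
$$\tilde H(z,w,w')=L(z,w)+|w'|^2+Mf(|w|^2+|w'|^2),$$
and let $\Psi_\delta$ act trivially on $w'$.

Consider first the region $|(w,w')|\ge w_0/4$. The Hessian of $L_0$ is bounded, and is uniformly positive in $z$. So the Hessian of $\tilde H\circ\Psi_0$ is uniformly positive definite there for large $M$. The same then holds for $\tilde H\circ\Psi_\delta$ with small $\delta$.

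In the remaining region, let $W$ be the $w$-component of $\Psi_\delta$, and put $t=|W|^2+|w'|^2$. We have $\|W-w\|_{C^2}\le C\delta^2$, and $|W(z,0)|\le C\delta^2|F(z)|$ by Gronwall's inequality. Consequently $|w|\le2|W|+C\delta^2m$, and the Hessian of $Mt^2$ is at least $Mt(|\omega|^2-C\delta^2|\xi|^2)$. Together with (\ref{4.10}), this gives, for large $M$ and then small $\delta$,
$$(\tilde H\circ\Psi_\delta)''[\xi,\omega,\omega']\ge\frac\gamma4\big(|\xi|^2+m^2|\omega|^2\big)+t|\omega|^2+2|\omega'|^2.$$
Thus $\tilde H\circ\Psi_\delta$ is convex, and its Hessian is positive definite off the circle $p_3\times\{0\}$.

\medskip
{\bf Step 6.} {\it Periodic solutions.}

We claim that for large $M$ every critical point of $G=\tilde H-I_k$ has $w=w'=0$. Clearly $w'=0$ and $|w|\le CM^{-1/3}<w_0/2$. Suppose that $w\ne0$. Then $\kappa(z)\ne0$ or $\beta(z)<0$, since otherwise $\nabla_wG$ is a positive multiple of $w$.

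If $z\in V$, then $z\in T_1$ and $\partial_uG=\ep(\partial_ug_1+|w|^2\partial_u\beta)$. So $z\in\Gamma_3$ by (\ref{4.4}). If $z\notin V$, then $z$ lies in a compact set whose only critical orbits for $K-I_k$ belong to $\Gamma_3^+$. For large $M$, the point $z$ is so close to $\Gamma_3^+$ that, near $z$, we have $e=0$ and $\kappa,\beta$ depend only on $\ell$. Then $\partial_uG=\ep\,\partial_ug_1$, and again $z\in\Gamma_3$ by Lemma 3.3.

At such a point of $\Gamma_3$ we have $\nabla_\zeta G=2\ep\kappa w\ne0$ if $\kappa\ne0$, and $\partial_\ell G=\ep\beta'(\ell)|w|^2>0$ if $\kappa=0$. This proves the claim. Now fix $M$, and then $\delta>0$.

The free critical orbits of $G$ therefore form $(\Gamma_2^+\cup\Gamma_3^+)\times\{0\}$. The Hessian of $G$ in $(v,w,w')$ is nondegenerate along both rays. On $\Gamma_2$ this follows from Step 2 and $e>0$. On $\Gamma_3$ it follows from (\ref{4.3}) for $3\le s\le4$, and from Step 2 and $\beta\ne0$ elsewhere. Lemma 3.4 gives a symmetric perturbation $\hat H$ of $\tilde H$ such that $\hat H-I_k$ has no free critical orbits. We take it so small in the strong topology that the conclusion of Step 5 persists.

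Finally define
$$H(z,w,w')=(\hat H\circ\Psi_\delta)(z,\delta w,\delta w').$$
By (\ref{4.5}), $H$ is the composition of $\hat H(z,\delta w,\delta w')$ with the time-one map of the Hamiltonian $S(z,\delta w)$. So these two Hamiltonians have conjugate flows. The function $\hat H(z,\delta w,\delta w')-I_k$ is invariant on $\cR_k$. Its Hessian has norm at most $6+O(\delta)$, up to the last perturbation, and we may assume that this is less than $2\pi$. By Lemma 3.1 there are no prime solutions.

The circle $p_3\times\{0\}$ is an orbit of minimal period $\frac12$, so (b) holds. Properties (a) and (c) follow from the form of the $b_j$ near $0$ and $\infty$, where $\nu_3$ is close to $2$.\hb

\section{Proof of Theorem 1.1}

It remains to raise all frequencies at infinity above $1$, and to adjust the growth at $0$ and $\infty$.

\medskip
{\bf Lemma 5.1.} {\it Let $H=Q+R$, where $Q$ is nonresonant and $R,\nabla R$ are bounded. Suppose that $H''$ is uniformly positive definite outside a compact set. Then $H$ can be changed outside an arbitrarily large ball so that it equals $Q$ near infinity, its Hessian stays positive definite where it is changed, and its $1$-periodic solutions stay the same.}

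{\bf Proof.} Take $Q+\chi(x/r)R$, where $\chi$ is a cut-off function equal to $1$ near $0$ and $r$ is large. Its Hessian is $\chi H''+(1-\chi)Q''+O(1/r)$. Its gradient differs from $\nabla Q$ by a uniformly bounded amount. Since $Q$ is nonresonant, all $1$-periodic solutions lie in a ball independent of $r$.\hb

\medskip
Write $Q\to Q'$ if some Hamiltonian with positive definite Hessian and without prime solutions equals $Q$ near $0$ and $Q'$ near infinity.

\medskip
{\bf Lemma 5.2.} {\it Let $Q$ and $Q'$ be nonresonant. If one frequency of $Q$ and all frequencies of $Q'$ exceed $1$, then $Q\to Q'$.}

{\bf Proof.} The relation is transitive. Indeed, the rescaling $H\mapsto r^2H(\cdot/r)$ preserves periods and fixes quadratic forms, so two such Hamiltonians can be joined along a large level set of their common quadratic form.

We use two moves. In each, the other coordinates keep their quadratic Hamiltonian, so they vanish on every $1$-periodic solution. After each move we apply Lemma 5.1.

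First, a frequency $\nu_j$ can be changed to any positive non-integer $\nu_j'$ on the same side of $1$. Use a function $\psi(\mu_j)$ whose derivative passes monotonically from $\nu_j$ to $\nu_j'$, so slowly that $\psi'+2\mu_j\psi''>0$. It has positive definite Hessian, and its minimal periods $1/\psi'$ differ from $1$.

Second, for small $\ep$ a pair of frequencies $(1-\ep,2-2\ep)$ can be changed to $(1+2\ep,2+\ep)$. On $\C^2$ take
$$I=\mu_1+2\mu_2,\qquad g=b(\mu_1+\mu_2)-\mu_2.$$
Here $b$ is convex, $b(s)=-s$ near $0$, $b'=2$ for large $s$, and $b''>0$ where $b'=0$. The only free critical orbit of $g$ lies on the $z_1$-axis, at the point $s_0$ where $b'=0$. It is nondegenerate and indefinite. For $s>s_0$, its level set $\mu_2=b(s)-b(s_0)$ reaches the $z_2$-axis at a circle where $b'>1$. So there is an escape ray. By Lemmas 3.3 and 3.4, with all $q_\ell$ nondegenerate, we can change $g$ on a compact set away from $0$ into a function $\hat g$ without free critical orbits. For small $\ep$, the Hamiltonian $I+\ep\hat g$ has positive definite Hessian, and it has no prime solutions by Lemma 3.1.

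These two moves raise the frequencies below $1$ one at a time, and the first move then gives $Q'$.\hb

\medskip
{\bf Proof of Theorem 1.1.} Start with the Hamiltonian of Proposition 4.1, and apply Lemma 5.1 to it. Join it, as in the proof of Lemma 5.2, to a Hamiltonian realizing $Q\to Q'$, where the frequencies of $Q'$ exceed $1$ and have pairwise irrational ratios.

Near infinity, replace $Q'$ by $\psi(Q')$. Here $\psi$ is convex, $\psi(t)=t$ up to a large value of $t$, and $\psi(t)=t^2+{\rm const}$ eventually. The periodic orbits in this region lie on the coordinate axes and have minimal periods less than $1$. Call the result $H_1$, normalized so that $H_1(0)=0$.

By Proposition 4.1(a), there is $c>0$ such that $\|H_1''\|<2\pi$ on $\{H_1\le c\}$. By Wirtinger's inequality, all nonconstant periodic solutions there have minimal period greater than $1$. Let $\varphi$ be convex, with $\varphi(t)=t^2$ near $0$ and $\varphi'=1$ for $t\ge c$, and put $H=\varphi\circ H_1$. This only slows down the flow in $\{H_1<c\}$, so $H$ has no prime solutions.

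The function $H$ is smooth, convex and nonnegative. It is $O(|x|^4)$ at $0$ and equals $Q'^2+{\rm const}$ near infinity. So (H1)-(H3) hold with $\mu=3$. Its Hessian is positive definite except at the origin and on the orbit in Proposition 4.1(b).\hb

\end{document}
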